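\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,mathtools}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Prn}{\mathrm{Pr}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\ft}{\mathfrak{t}}
\DeclareMathOperator{\dvg}{div}
\DeclareMathOperator{\curl}{curl}

\title[Anomalous dissipation by stationary Navier--Stokes flows]{Anomalous dissipation due to advection by stationary solutions of randomly forced Navier--Stokes equations with friction}
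\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a passive scalar advected by the Navier--Stokes equations with a fractional friction and an additive noise with power-law spectrum. The friction and the covariance of the noise depend neither on time nor on the viscosity. In two dimensions, for friction of any order in $(0,1)$ and an open range of trace-class noises, we prove that the mean square of every scalar decays exponentially. The rate and the prefactor are uniform as viscosity and diffusivity vanish at bounded Prandtl number. This gives the zeroth law of scalar turbulence in the statistically stationary state of the fluid. In two and three dimensions, and for a wider range of exponents, we prove anomalous dissipation on arbitrarily short time intervals. We also identify the exponent of pair dispersion, which can be arbitrarily close to Richardson's.
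\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A dye stirred by a turbulent fluid becomes homogeneous in a time that appears not to depend on its molecular diffusivity. The standard model is
\begin{equation}\label{eq:scalar}
\partial_t\rho+v\cdot\nabla\rho=\nu\Delta\rho
\end{equation}
on the torus $\T^d=(\R/2\pi\Z)^d$, $d=2,3$. Here $v$ is divergence-free, $\nu\in(0,1]$, and $\rho_0\in L^2$ has zero mean. For bounded $v$,
\begin{equation}\label{eq:balance}
\|\rho_0\|_{L^2}^2-\|\rho_t\|_{L^2}^2=2\nu\int_0^t\|\nabla\rho_s\|_{L^2}^2\,ds,
\end{equation}
and the dissipation is called anomalous if this quantity does not vanish as $\nu\to0$.

As stressed in \cite{MK99}, the relevant velocity is a solution of the Navier--Stokes equations kept in motion by external stirring. At fixed viscosity a Leray--Hopf solution lies in $L^2_tH^1_x$, which rules out the anomaly \cite{BCC22}. Hofmanov\'a, Pappalettera, Zhu and Zhu \cite{HPZZ} avoid this obstruction by adding a friction and a noise whose strengths diverge at $t=1$. Their velocity dissipates every scalar, but it blows up at that time, and the anomaly is tied to the blow-up.

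This leaves the question of whether a fluid in a statistically steady state, stirred in the same way at all times, dissipates scalars anomalously when its viscosity vanishes together with $\nu$. We answer it for the system
\begin{equation}\label{eq:NS}
\begin{cases}
dv+(v\cdot\nabla)v\,dt+\nabla p_v\,dt=\mu\Delta v\,dt-|\nabla|^zv\,dt+\sigma\,dW,\\
\dvg v=0,
\end{cases}
\end{equation}
with zero mean. The friction is $|\nabla|^z=(-\Delta)^{z/2}$ with $z>0$, and the intensity $\sigma>0$ is arbitrary. The Wiener process $W$ has covariance
\begin{equation}\label{eq:cov}
\E\,W_t(x)\otimes W_s(y)=(t\wedge s)\sum_{k\in\Z^d\setminus\{0\}}|k|^{z-d-2\alpha}\cos(k\cdot(x-y))\,\Pi_k,
\qquad \Pi_k=I-\frac{k\otimes k}{|k|^2}.
\end{equation}
Power-law stirring of this kind is classical in statistical physics \cite{DM79}. It is normalized so that $\alpha$ is the H\"older exponent at which noise and friction balance.

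\subsection{Main results}
Put
\[
\xi:=2\alpha+z,\qquad \gamma:=2-\xi .
\]
Throughout the paper we assume
\begin{equation}\label{eq:H}
\alpha>0,\qquad 0<\gamma<z .
\end{equation}
Equivalently, $\max\{0,1-z\}<\alpha<1-z/2$. In particular $z<2$, $1<\xi<2$ and $\gamma<1$. We fix an arbitrary bound $\Prn\ge1$ for the Prandtl number, and consider
\begin{equation}\label{eq:Pr}
0<\nu\le1,\qquad \mu\le\Prn\,\nu .
\end{equation}
Constants may depend on $d,\alpha,z,\sigma,\Prn$, but never on $\mu$ or $\nu$. The viscosity $\mu$ is positive unless we say otherwise.

\begin{thm}\label{thm:2d}
Let $d=2$ and
\begin{equation}\label{eq:H2}
0<\gamma<\min\{z^2/2,\ 2-2z\}.
\end{equation}
There are $C,c>0$ such that, for all $\mu,\nu$ as in \eqref{eq:Pr}, every divergence-free $v_0\in L^2$ and every $\rho_0\in L^2$, both of zero mean, the solution of \eqref{eq:NS} and \eqref{eq:scalar} satisfies
\[
\E\|\rho_t\|_{L^2}^2\le C\,(1+\|v_0\|_{L^2}^2)\,e^{-ct}\,\|\rho_0\|_{L^2}^2\qquad\text{for all }t\ge0 .
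\]
\end{thm}

For every $z\in(0,1)$, condition \eqref{eq:H2} holds on a nonempty open interval of exponents $\alpha$. An example is $z=1/2$, $\alpha=7/10$. The inequality $\gamma<2-2z$ says that $W$ is of trace class, so energy is injected at a finite rate.

The next statement concerns the stationary state. Its case $\mu=0$ provides one H\"older continuous velocity field that works for all $\nu$.

\begin{cor}\label{cor:stat}
Let $d=2$ and assume \eqref{eq:H2}. For $\mu>0$, every stationary solution $v$ of \eqref{eq:NS} has the properties below. For $\mu=0$ there is a stationary, probabilistically weak solution that has them.
\begin{enumerate}
\item[(i)] $\E\sup_{t\in[0,1]}\|v_t\|_{C^a}^m\le C_{a,m}$ for all $0<a<\alpha$ and $m\ge1$.
\item[(ii)] For every $t>0$ there is $c_t>0$ such that, for all $\nu$ as in \eqref{eq:Pr} and all zero-mean $\rho_0\in L^2$,
\[
\E\|\rho_t\|_{L^2}^2\le\min\{1-c_t,\ Ce^{-ct}\}\,\|\rho_0\|_{L^2}^2 .
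\]
\item[(iii)] Let $g\in L^2$ have zero mean and let $b$ be a real Brownian motion independent of $v$. For all $\nu$ as in \eqref{eq:Pr}, the equation $d\rho+v\cdot\nabla\rho\,dt=\nu\Delta\rho\,dt+g\,db$ has a stationary solution with
\[
2\nu\,\E\|\nabla\rho\|_{L^2}^2=\|g\|_{L^2}^2,\qquad \E\|\rho\|_{L^2}^2\le C\|g\|_{L^2}^2 .
\]
\end{enumerate}
\end{cor}

Part (iii) is the zeroth law of scalar turbulence: the dissipation rate is independent of $\nu$ while the variance stays bounded.

In the whole range \eqref{eq:H}, and in three dimensions, the anomaly occurs before the solution can become singular. Let $T_*\in(0,\infty]$ be the lifetime of the H\"older continuous solution of \eqref{eq:NS}. Consider two tracers
\begin{equation}\label{eq:tracers}
dX=v(X)\,dt+\sqrt{2\nu}\,dB,\qquad dY=v(Y)\,dt+\sqrt{2\nu}\,dB',\qquad R:=X-Y,
\end{equation}
where $B,B'$ are standard Brownian motions in $\R^d$ and $B,B',W$ are independent.

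\begin{thm}\label{thm:local}
Let $d\in\{2,3\}$, assume \eqref{eq:H}, and let $v_0\in C^\alpha$ be divergence-free with zero mean.
\begin{enumerate}
\item[(i)] For every $t>0$ there is $c_t>0$ such that, for all $\mu,\nu$ as in \eqref{eq:Pr} and all zero-mean $\rho_0\in L^2$,
\[
2\nu\,\E\int_0^{t\wedge T_*}\|\nabla\rho_s\|_{L^2}^2\,ds\ge c_t\|\rho_0\|_{L^2}^2 .
\]
\item[(ii)] If the tracers start from the same point, then for every $\epsilon>0$
\[
\lim_{t\downarrow0}\ \liminf_{\nu\downarrow0}\ \inf_{0<\mu\le\Prn\,\nu}
\PP\Big(t<T_*,\ \ t^{2/\gamma+\epsilon}\le|X_t-Y_t|^2\le t^{2/\gamma-\epsilon}\Big)=1 .
\]
\end{enumerate}
\end{thm}

Kolmogorov's exponent $\alpha=1/3$ is admissible in Theorem \ref{thm:local} for $2/3<z<4/3$. As $z\downarrow2/3$, the dispersion exponent $2/\gamma$ tends to Richardson's value $3$.

\subsection{Known deterministic results}
The examples of \cite{DEIJ,CCS} are mixing flows that accelerate towards a singular time. Armstrong and Vicol \cite{AV} used iterated homogenization to build a H\"older field with no distinguished time; see also \cite{BSW26}. Hess-Childs and Rowan \cite{HCR} found a H\"older field that dissipates all data completely as $\nu\to0$.

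Some of these constructions can be made to solve a fluid equation. Bru\`e and De Lellis \cite{BDL} insert a designed velocity into the Navier--Stokes equations and define the force as the residual, which depends on the viscosity. Burczak, Sz\'ekelyhidi and Wu \cite{BSW} use convex integration to select weak Euler solutions that dissipate scalars along a sequence of diffusivities. In all these works the velocity is built for the purpose of dissipating.

\subsection{Known stochastic results}
For Kraichnan's white-in-time velocity \cite{Kr68}, anomalous dissipation and the separation of trajectories are well understood \cite{BGK,LJR,Ro24,DGP}. For the stochastic Navier--Stokes equations with fixed viscosity and regular noise, scalars decay on the time scale $|\log\nu|$ \cite{BBPS}, so there is no anomaly. Armstrong, Bou-Rabee and Kuusi \cite{ABK} treat frozen random drifts of regularity close to $-1$.

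For random H\"older fields, the sweeping of small eddies by large ones is decisive. If the small eddies are not carried along, a tracer crosses them too fast. This is predicted to change the dispersion law \cite{TD}. Colombo, Hess-Childs and Rowan \cite{CHR} prove that it restores uniqueness of trajectories above regularity $1/2$, away from zeros, for a class of autonomous random fields. Other obstructions are given in \cite{BBDM}. Chaves, Gaw\k{e}dzki, Horvai, Kupiainen and Vergassola \cite{CGHKV} remove sweeping by postulating Gaussian statistics in the frame of a particle. They predict Kraichnan behaviour when eddies are short-lived; see \cite{Fa03} for related limit theorems.

Apart from \cite{HPZZ}, the closest result is that of Fefferman and Mayboroda \cite{FM}, complemented by \cite{DL}. They define a kinematic random field whose small eddies are moved by the larger ones, and prove Richardson's law and anomalous dissipation at small Kubo number. They reach the scaling that corresponds to $\gamma=z$, which we do not. Their field is prescribed and is not obtained from a fluid equation.

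\subsection{Our contribution}
To our knowledge, these are the first results on scalar anomalous dissipation in which the velocity solves a fluid equation with a fixed, time-homogeneous additive noise. Only the equation is chosen. The transport of small eddies, which is built into the model of \cite{FM}, is performed here by the nonlinearity. The Gaussian statistics in the frame of a particle, which are assumed in \cite{CGHKV}, are derived to leading order.

The proof depends on the nonlinear term. For $z<1$ it is larger than the friction at small scales, and it produces the cancellation in Lemma \ref{lem:corrector}. Theorem \ref{thm:2d} covers every $\alpha\in(1/2,1)$ for suitable $z$. In that range \cite{CHR} suggests that the conclusion would fail without the nonlinearity, although we do not prove this.

A second ingredient is a H\"older bound in two dimensions that is global in time and uniform in the viscosity (Proposition \ref{prop:global}). It holds even though the noise injects enstrophy at an infinite rate.

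The results have three limitations. The roughness of $v$ comes from the noise and not from an energy cascade, and we say nothing about anomalous dissipation of the kinetic energy of $v$. The friction is needed. Finally, we do not treat the stationary state in three dimensions.

\subsection{Organization of the paper}
Section \ref{sec:ideas} fixes the setting, proves the identity on which the argument rests, and outlines its use. Section \ref{sec:transport} is a preliminary step on white-in-time velocities. Section \ref{sec:v} contains the estimates on $v$. In Section \ref{sec:main} we analyse the tracers and prove the main results.

\section{Main ideas of the proof}\label{sec:ideas}

\subsection{Structure of the noise and of the solutions}
Let $\chi$ be smooth and radial, with $0\le\chi\le1$, $\chi=1$ on $\{|k|\le1\}$ and $\chi=0$ on $\{|k|\ge2\}$. For $K>0$ let $P_{\le K}$ be the Fourier multiplier with symbol $\chi(k/K)$. For $N\in\{1,2,4,\dots\}$ let $P_N=P_{\le N}-P_{\le N/2}$. We write $f_N=P_Nf$, $f_{\le K}=P_{\le K}f$ and $f_{>K}=f-f_{\le K}$. Sums over frequencies are dyadic. From now on $\|\cdot\|_p$ is the norm of $L^p$. On zero-mean functions we use the H\"older norm $\|f\|_{C^a}=\sup_NN^a\|f_N\|_\infty$, $0<a<1$. The Leray projector is $\Pi$, and $\langle y\rangle=(1+|y|^2)^{1/2}$.

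The law of $W$ is invariant under translations, its covariance is even, and $\E|W_N(1,x)|^2\le CN^{z-2\alpha}$.

We use the standard solution theory at fixed $\mu>0$, for which the friction is a dissipative term of lower order. The stochastic convolution is continuous with values in $C^\alpha$. After subtracting it, the usual fixed point argument gives a unique maximal solution for each $v_0\in C^{a'}$, $0<a'\le\alpha$. This solution is a Markov process and belongs to $C([0,T_*);C^a)$ for $a<a'$. Its $C^a$ norm is unbounded near $T_*$ if $T_*<\infty$.

If $d=2$ and $\alpha>z/2$, there is a unique global Leray--Hopf solution for every $v_0\in L^2$, and stationary solutions exist \cite{KS}. The solution lies in the Ladyzhenskaya--Prodi--Serrin class $L^4_{t,x}$ locally in time, hence in $C((0,\infty);C^a)$ for $a<\alpha$. It\^o's formula for the energy and $|\nabla|^z\ge1$ give, uniformly in $\mu$,
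\begin{equation}\label{eq:energy}
\E\|v_t\|_2^2\le e^{-2t}\|v_0\|_2^2+C,\qquad \E\sup_{t\le2}\|v_t\|_2^m\le C_m(1+\|v_0\|_2^m),
\end{equation}
as well as $\E\|v\|_2^m\le C_m$ for stationary solutions.

For $s\le t<T_*$ let $S_{s,t}$ be the solution operator of \eqref{eq:scalar}, and let $\Gamma^y_t=S_{0,t}\delta_y$. The operator $S_{s,t}$ preserves positivity, mass and constants, and contracts every $L^p$. The equations \eqref{eq:tracers} have unique strong solutions up to $T_*$ \cite{Ve}, which we regard as $\R^d$-valued. The initial positions will be independent of each other and of the noises. Given $v$, the two tracers are then independent, and their laws on $\T^d$ evolve by $S_{0,t}$.

\subsection{Finding a transport noise along trajectories}
As in \cite{DP,HPZZ}, we add a corrector that exchanges the velocity for the noise that drives it. We apply it to the tracers, one frequency at a time. Define
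\[
A=|\nabla|^z-(\mu+\nu)\Delta,\qquad w_N=A^{-1}v_N,\qquad
G^U_N=A^{-1}P_N\Pi\dvg\big((v-U)^{\otimes2}\big)\quad(U\in\R^d).
\]

\begin{lem}\label{lem:corrector}
We have $G_N^U=G_N^0-U\cdot\nabla w_N$. For $0<a<1$, $j\in\{0,1\}$ and $|x-x'|\le1/N$,
\begin{equation}\label{eq:G}
\big|\big(\nabla^jG_N^{v(x)}\big)(x')\big|\le C\|v\|_{C^a}^2N^{1+j-z-2a}.
\end{equation}
With $Q_N^X:=G_N^{v(X)}(X)$,
\begin{equation}\label{eq:key}
v_N(X)\,dt=-d\big(w_N(X)\big)-Q_N^X\,dt+\sigma(A^{-1}dW_N)(X)+\sqrt{2\nu}\,\nabla w_N(X)\,dB .
\end{equation}
The same identity holds with $\partial_i$ applied to each of $v_N,w_N,G_N^U,W_N$. Finally, $Q_N^X=\mathcal Q_N(v(X+\cdot))$, where
\begin{equation}\label{eq:Q}
\mathcal Q_N(f)=\int_{\R^d}\mathcal K_N(y):(f(y)-f(0))^{\otimes2}\,dy,\qquad
|\mathcal K_N(y)|\le C_mN^{d+1-z}\langle Ny\rangle^{-m}
\end{equation}
for every $m$, and the kernel $\mathcal K_N$ is odd.
\end{lem}

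\begin{proof}
The first claim follows from $\dvg((v-U)^{\otimes2})=\dvg(v\otimes v)-U\cdot\nabla v$. The symbol of $A^{-1}P_N\Pi\dvg$ is odd. It equals $N^{1-z}$ times a smooth function of $k/N$, supported in an annulus, whose derivatives are bounded uniformly in $N,\mu,\nu$. This gives \eqref{eq:Q}, and the same kernel bound with an extra factor $N$ for the gradient. Estimate \eqref{eq:G} follows as in \cite{CET}.

The field $w_N$ is a trigonometric polynomial and solves
\[
dw_N=\big(\mu\Delta w_N-|\nabla|^zw_N-G_N^0\big)\,dt+\sigma A^{-1}dW_N .
\]
It\^o's formula for $w_N(X)$ adds the terms $(v(X)\cdot\nabla w_N+\nu\Delta w_N)(X)\,dt+\sqrt{2\nu}\,\nabla w_N(X)\,dB$. This yields \eqref{eq:key}. The computation for $\partial_iw_N$ is identical.
\end{proof}

Only increments of $v$ appear in $Q_N^X$, because the tracer and the fluid move with the same velocity. Summing \eqref{eq:key} over $N$ suggests that two nearby tracers separate as if driven by the transport noise $\sigma|\nabla|^{-z}\partial_tW$. At distance $r$ this noise has relative diffusivity $r^\xi$, so the distance doubles in a time of order $r^\gamma$. These times are summable over dyadic scales because $\gamma>0$.

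The remainder $Q_N^X$ is not small. For $N\sim1/r$ it has size $r^{\xi-1}$, which over the time $r^\gamma$ could move a tracer by $r$. However, in the frame of the tracer the velocity at scale $r$ is close to a Gaussian field with correlation time $r^z\ll r^\gamma$. Since $\mathcal K_N$ is odd, $Q_N^X$ averages to zero.

Thus we can compute the law of $|R|$ over a window of scales. A second moment argument, in the spirit of \cite{DKK,BBPS}, then shows that a small blob of scalar forgets its shape and position in $L^1$. The errors are powers of $r$, so they can be summed over all scales between $\sqrt\nu$ and a fixed one. It follows that $\Gamma_t^y$ and $\Gamma^{y'}_t$ overlap when $|y-y'|$ is below a threshold independent of $\nu$. This forces every initial condition to dissipate.

\section{Pair separation by transport noise}\label{sec:transport}

For a field $f$ we write $[f]=f(X)-f(Y)$. The martingale
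\begin{equation}\label{eq:M}
M_t=\sigma\int_0^t\big[|\nabla|^{-z}dW\big]
\end{equation}
has quadratic variation $d\langle M\rangle_t=D_\T(R_t)\,dt$, where
\[
D_\T(x)=2\sigma^2\sum_{k\ne0}|k|^{-d-\xi}(1-\cos k\cdot x)\,\Pi_k .
\]
Let $D(x)$ be the same expression with an integral over $\R^d$ in place of the sum. The $k$-gradient of the summand is bounded by $C|k|^{-d-\xi-1}\min\{|k|^2|x|^2,|k||x|\}$. Since $1<\xi<2$, comparison on unit cubes gives
\begin{equation}\label{eq:DT}
|D_\T(x)-D(x)|\le C|x|^2\qquad(|x|\le1).
\end{equation}
The matrix $D$ is isotropic, divergence-free and homogeneous of degree $\xi$. Hence $D(x)=c_0|x|^\xi\big(I+\frac{\xi}{d-1}\Pi_x\big)$ for some $c_0>0$. A direct computation gives
\begin{equation}\label{eq:Bessel}
\tfrac12D:\nabla^2\big(\varphi(|x|^\gamma)\big)=\kappa_0\,(b\varphi''+n\varphi')\big|_{b=|x|^\gamma},
\qquad \kappa_0=\frac{c_0\gamma^2}2,\quad n=\frac d\gamma .
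\end{equation}
This is the known reduction of the Kraichnan pair distance to a Bessel process \cite{BGK,CGHKV}. By \cite[Chapter XI]{RY}, the semigroup of $b\partial_b^2+n\partial_b$ on $[0,\infty)$ is
\begin{equation}\label{eq:kernel}
\mathsf P^n_t\varphi(b)=t^{-n}\int_0^\infty\mathsf H\Big(\frac bt,\frac{b'}t\Big)\varphi(b')\,(b')^{n-1}db',
\qquad \mathsf H(s,s')=e^{-s-s'}\sum_{j\ge0}\frac{(ss')^j}{j!\,\Gamma(j+n)} .
\end{equation}
Integration by parts gives $\partial_b\mathsf P^n_t=\mathsf P_t^{n+1}\partial_b$. So $\mathsf P_t^n$ does not increase the $C^2$ norm.

The next statement is a local limit theorem that tolerates small errors in the quadratic variation.

\begin{prop}\label{prop:llt}
Let $\varepsilon,\tau\in(0,1]$. Let $x_t$ be a continuous local martingale in $\R^d$ and $\fs\le\tau$ a stopping time. Assume that $|x_t|\le2$ and $|\frac{d}{dt}\langle x\rangle_t-D(x_t)|\le\varepsilon^3$ for $t\le\fs$, and that
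\[
\PP(\fs<\tau)\le\varepsilon,\qquad \sup_t\PP(t<\fs,\ |x_t|\le\varepsilon)\le\varepsilon .
\]
Let $g$ be a smooth radial probability density supported in $\{|x|\le\varrho\}$, where $\varrho^\gamma\le\tau$, and assume $|x_0|\le\varrho$. Then
\[
\big|\E g(x_\fs)-c_*\tau^{-n}\big|\le C\varepsilon^\gamma\|g\|_{C^2}+C\varrho^\gamma\tau^{-n-1},
\]
where $c_*$ depends only on $d,\xi,\sigma$.
\end{prop}

\begin{proof}
Write $g(x)=\varphi(|x|^\gamma)$. Since $\nabla g(0)=0$ and $\gamma<1$, we have $\|\varphi\|_{C^2}\le C\|g\|_{C^2}$. Set
\[
\phi(t,x)=\big(\mathsf P^n_{\kappa_0(\tau-t)}\varphi\big)\Big(|x|^\gamma\big(1-\chi(2x/\varepsilon)\big)\Big).
\]
For $|x|\le2$ we have $|\partial_t\phi|\le C\|g\|_{C^2}$ and $|\nabla^2\phi|\le C\|g\|_{C^2}(|x|\vee\varepsilon)^{-\xi}$. By \eqref{eq:Bessel}, the function $\partial_t\phi+\frac12D:\nabla^2\phi$ vanishes for $|x|\ge\varepsilon$. For $|x|\le\varepsilon$ it is bounded by $C\|g\|_{C^2}$. It\^o's formula therefore gives
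\[
|\E\phi(\fs,x_\fs)-\E\phi(0,x_0)|\le C\varepsilon\|g\|_{C^2}.
\]
Removing the cutoff changes $\phi$ by at most $C\varepsilon^\gamma\|g\|_{C^2}$. Since $\PP(\fs<\tau)\le\varepsilon$, we obtain
\[
\big|\E g(x_\fs)-\E\,\mathsf P^n_{\kappa_0\tau}\varphi(|x_0|^\gamma)\big|\le C\varepsilon^\gamma\|g\|_{C^2}.
\]
In \eqref{eq:kernel} we now have $b,b'\le\varrho^\gamma$, so $\mathsf H=\mathsf H(0,0)+O(\varrho^\gamma/\tau)$. Finally, $\varphi\ge0$ and $\int_0^\infty\varphi(b)b^{n-1}db=\gamma/|\mathbb S^{d-1}|$, because $g$ is a probability density.
\end{proof}

\section{Estimates on \texorpdfstring{$v$}{v}}\label{sec:v}

All estimates in this section are uniform in $\mu>0$.

\subsection{Estimates at one frequency}
We first record three facts. Let $p$ be an even integer. For vector fields, powers are taken componentwise and $\|f\|_p^p=\sum_i\int f_i^p$.

The first is a form of the generalized Bernstein inequality \cite{CMZ}. For smooth $f$ and $K>0$,
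\begin{equation}\label{eq:Bern}
\langle f^{p-1},|\nabla|^zf\rangle\ge c\int_{\R^d}\frac{\|f(\cdot+y)-f\|_p^p}{|y|^{d+z}}\,dy\ge cK^z\|f_{>K}\|_p^p .
\end{equation}
The left inequality uses the singular integral form of $|\nabla|^z$ and $(s-t)(s^{p-1}-t^{p-1})\ge c|s-t|^p$. The right one follows from Jensen's inequality. Indeed, the kernel of $P_{\le K}$ on $\R^d$ has integral one, has bounded $L^1$ norm, and is at most $CK^{-z}|y|^{-d-z}$ in modulus.

Second, let $f$ take values in a finite-dimensional space of trigonometric polynomials and solve
\[
df+(u\cdot\nabla f+|\nabla|^zf-\mu\Delta f+F)\,dt=dV,\qquad\dvg u=0,
\]
where $V$ is a Wiener process with $\E|V_1(x)|^2\le\varsigma^2$ for all $x$. For a constant $y_*>0$ put $y=(\|f\|_p^p+y_*^p)^{1/p}$. It\^o's formula and the concavity of $s\mapsto s^{1/p}$ give
\begin{equation}\label{eq:Ito}
dy\le-y^{1-p}\langle f^{p-1},|\nabla|^zf+F\rangle\,dt+C\varsigma^2y_*^{-1}dt+dm,\qquad d\langle m\rangle\le C\varsigma^2dt,
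\end{equation}
where $dm=y^{1-p}\langle f^{p-1},dV\rangle$.

Third, if $m$ is a continuous martingale with $d\langle m\rangle\le\varsigma^2dt$ and $\lambda>0$, then
\begin{equation}\label{eq:conv}
\PP\Big(\sup_{t\le2}\Big|\int_0^te^{-\lambda(t-s)}dm_s\Big|>x\varsigma\lambda^{-1/2}\Big)\le C(1+\lambda)e^{-cx^2}.
\end{equation}
To see this, cover $[0,2]$ by intervals of length $1/\lambda$, and on each apply the exponential martingale inequality to $\int_0^te^{\lambda s}dm_s$.

\begin{lem}\label{lem:block}
Let $\Phi_N=(\|\nabla v_{\le N/8}\|_\infty+N\|v_{>N/8}\|_\infty)\|v_{>N/8}\|_\infty$. For every $\epsilon>0$ there is a random variable $\Xi\ge1$, with $\PP(\Xi>x)\le Ce^{-cx^2}$ uniformly in $v_0$, such that
\[
\|v_N(t)\|_\infty\le CN^\epsilon\Big(e^{-cN^z(t-s)}\|v_N(s)\|_\infty+\min\{t-s,N^{-z}\}\sup_{[s,t]}\Phi_N+\Xi N^{-\alpha}\Big)
\]
for all $N$ and all $0\le s\le t\le2$ with $t<T_*$.
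\end{lem}

\begin{proof}
Let $u=v_{\le N/8}$ and $h=v-u$. Since $P_Nu=0$ and $P_N(u\otimes u)=0$,
\[
F:=P_N\Pi\dvg(v\otimes v)-u\cdot\nabla v_N=[P_N\Pi,u\cdot\nabla]h+P_N\Pi\big(h\cdot\nabla u+\dvg(h\otimes h)\big).
\]
Writing the commutator with its kernel, we get $\|F\|_\infty\le C\Phi_N$. Apply \eqref{eq:Ito} with $f=v_N$, $y_*=N^{-\alpha}$ and $\varsigma^2=CN^{z-2\alpha}$. By \eqref{eq:Bern} with $K=N/4$, and since $y^{1-p}\|f\|_p^p\ge y-y_*$,
\[
dy\le\big(-cN^zy+CN^{z-\alpha}+C\Phi_N\big)\,dt+dm .
\]
By \eqref{eq:conv} and a union bound, the stochastic convolutions are at most $\Xi N^{\epsilon/2-\alpha}$ for all $N$. Integrate the inequality from $s$ to $t$, and use $\|v_N\|_\infty\le CN^{d/p}y$ with $d/p\le\epsilon/2$.
\end{proof}

Let $\ft^a_K=\inf\{t:\|v_t\|_{C^a}\ge K\}$. Note that $t<\ft_K^a$ implies $t<T_*$.

\begin{lem}\label{lem:short}
Let $\max\{0,1-z\}<a<a'\le\alpha$ and $\kappa=\frac{a+z-1}{2z}$. If $K\ge C\|v_0\|_{C^{a'}}$, $t\le1$ and $Ct^\kappa K\le1$, then $\PP(\ft_K^a\le t)\le Ce^{-cK^2}$.
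\end{lem}

\begin{proof}
We have $\Phi_N\le CN^{1-2a}\|v\|_{C^a}^2$ and $\min\{t,N^{-z}\}\le t^\kappa N^{-z(1-\kappa)}$. Use Lemma \ref{lem:block} on $[0,\ft_K^a]$ with $\epsilon=\min\{a'-a,z\kappa\}$. On the event $\{\ft_K^a\le t\}$ it gives $K\le C'(\|v_0\|_{C^{a'}}+t^\kappa K^2+\Xi)$. If $C\ge4C'$, this forces $\Xi\ge K/(2C')$.
\end{proof}

\subsection{Global estimates in dimension two}
At fixed $\mu$ there is a frequency above which friction dominates strain, in the spirit of the dissipation wavenumber of \cite{CS}. We show that this frequency comes down from infinity in a time independent of $\mu$.

\begin{prop}\label{prop:global}
Let $d=2$ and assume \eqref{eq:H2}. For $0<a<\alpha$ and $m\ge1$ there is $C$ such that
\[
\E\sup_{t\in[1,2]}\|v_t\|_{C^a}^m\le C(1+\|v_0\|_2)^C .
\]
\end{prop}

\begin{proof}
The inequality $\gamma<z^2/2$ allows us to fix $\beta',\beta$ with
\begin{equation}\label{eq:beta}
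1-\alpha<\frac{2(1-\alpha)+z}{2+z/2}<\beta'<\beta<z<1 .
\end{equation}
Let $\epsilon>0$ be small in terms of these exponents and of $\alpha-a$. Put $E=1+\sup_{[0,2]}\|v\|_2$. We say that $\mathcal H(N,s)$ holds if
\[
K\|v_K(t)\|_\infty\le\max\{K,N\}^\beta\qquad\text{for all dyadic $K$ and all }t\in[s,2].
\]
Since $1-\beta<\alpha$ and $\mu>0$, almost surely $\mathcal H(N,1/2)$ holds for all large $N$.

Let $N_*$ be the least dyadic number above $C(E\Xi)^{1/\epsilon}$. Here $C$ is large, and $\Xi$ is the variable of Lemma \ref{lem:block}, enlarged once in Step 2. We claim that for some $\eta>0$,
\begin{equation}\label{eq:descent}
\mathcal H(N,s)\ \Longrightarrow\ \mathcal H(N/2,\,s+N^{-\eta})\qquad\text{for }N\ge N_*,\ \ \tfrac12\le s\le1 .
\end{equation}
Assume $\mathcal H(N,s)$.

\emph{Step 1: high frequencies.}
Let $h_K(s')=\sum_{K'\ge K}\sup_{[s',2]}\|v_{K'}\|_\infty$. For $K'\ge K\ge N$ and $s'\ge s$, the hypothesis gives $\Phi_{K'}\le C(K')^{\beta+\epsilon}h_{K/4}(s')$ on $[s',2]$. Summing Lemma \ref{lem:block} over $K'\ge K$, we get
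\[
h_K(s'+N^{-z/2})\le CK^{-(z-\beta)/2}h_{K/4}(s')+CK^{2\epsilon-\alpha}.
\]
Also $h_K(s)\le C$ for $K\ge N$. After $j=\lceil2/(z-\beta)\rceil$ iterations,
\begin{equation}\label{eq:high}
h_K(s_1)\le CK^{2\epsilon-\alpha}\qquad\text{for }K\ge4^jN,\qquad s_1:=s+jN^{-z/2}.
\end{equation}

\emph{Step 2: the vorticity at low frequencies.}
Fix an even $p\ge2/\epsilon$. Put $L=4^jN$, $u=v_{\le L}$, $h=v-u$ and $P=P_{\le2pL}$, and define
\[
\zeta=\curl u,\qquad \omega=\curl Pv,\qquad H=N^{1-\alpha+2\epsilon},\qquad y_*=N^{\beta'},\qquad y=(\|\omega\|_p^p+y_*^p)^{1/p}.
\]
On $[s_1,2]$ we have
\[
N\|h\|_\infty+\|\omega-\zeta\|_\infty\le CH\le Cy_*,\qquad \|\nabla u\|_\infty+y\le CN^z .
\]
The equation for $\omega$ is
\[
d\omega+(u\cdot\nabla\omega+|\nabla|^z\omega-\mu\Delta\omega+F_1+F_2)\,dt=\sigma\,d\curl PW,
\]
where
\[
F_1=[P,u\cdot\nabla]\curl h+P(h\cdot\nabla\zeta),\qquad F_2=P\curl\dvg(h\otimes h).
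\]
Integrating by parts in the commutator, we find $\|F_1\|_\infty\le CH\|\nabla u\|_\infty$ and $\|F_2\|_\infty\le CH^2$.

The operator $P$ acts as the identity on $\zeta^{p-1}$ and on $u\cdot\nabla\zeta^{p-1}$. Hence the commutator is orthogonal to $\zeta^{p-1}$. So is $P(h\cdot\nabla\zeta)$, because $\dvg h=0$. Therefore
\[
|\langle\omega^{p-1},F_1+F_2\rangle|\le\|\omega^{p-1}-\zeta^{p-1}\|_1\|F_1\|_\infty+Cy^{p-1}H^2\le Cy^{p-2}H^2N^z .
\]

Next, $\|\omega_{\le K}\|_p\le CK^2E$ by Bernstein's inequality. Choose $K$ so that the right side equals $\|\omega\|_p/2$. Then \eqref{eq:Bern} gives the superlinear damping
\[
\langle\omega^{p-1},|\nabla|^z\omega\rangle\ge cE^{-z/2}\|\omega\|_p^{p+z/2}.
\]
Set $\lambda=N^{-\epsilon}y_*^{z/2}$, a positive power of $N$. The last expression is at least $\lambda y^p$ when $y\ge2y_*$. By \eqref{eq:beta}, for small $\epsilon$,
\begin{equation}\label{eq:room}
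H^2N^z\le N^{-5\epsilon}\lambda y_*^2 .
\end{equation}
Now apply \eqref{eq:Ito} with $\varsigma^2=CH^2N^z$. On $[s_1,2]$ we obtain $dy\le(-\lambda y+3\lambda y_*)\,dt+dm$.

The martingale $m$ is defined on all of $[0,2]$ and depends only on $N$. By \eqref{eq:conv} we can enlarge $\Xi$, keeping Gaussian tails, so that its stochastic convolution is at most $\Xi N^\epsilon\varsigma\lambda^{-1/2}$ for every $N$. For $N\ge N_*$ this is at most $y_*$, by \eqref{eq:room}. Hence
\[
y(t)\le CN^ze^{-\lambda(t-s_1)}+5y_*\le6y_*\qquad\text{for }t\in[s_1+\lambda^{-1/2},2].
\]
For these $t$ and for $K\le N$ we get $K\|v_K\|_\infty\le CN^{2/p}y\le CN^{\beta'+\epsilon}\le(N/2)^\beta$. This proves \eqref{eq:descent}.

\emph{Step 3: conclusion.}
We may assume $\sum_{N\ge N_*}N^{-\eta}\le1/4$. Downward induction gives $\mathcal H(N_*,3/4)$. Together with \eqref{eq:high} for $N=N_*$, this yields $\sup_{[1,2]}\|v\|_{C^a}\le CN_*$. The moments of $N_*$ are controlled by \eqref{eq:energy}.
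\end{proof}

\section{Anomalous dissipation by solutions of the Navier--Stokes equations}\label{sec:main}

In this section $d\in\{2,3\}$, and we assume only \eqref{eq:H} and \eqref{eq:Pr}. We use a small exponent $\delta>0$ and a bound $K\ge1$. The length $r$ is always small in terms of $\delta$ and $K$.

We write $F\preceq G$ if $F\le r^{-C\delta}G$ with $C$ depending only on $d,\alpha,z$. This notation absorbs constants and powers of $\log(1/r)$. An event is \emph{overwhelming} if its complement has probability $O(r^m)$ for every $m$. If $m_t$ is a continuous martingale with $d\langle m\rangle\le\varsigma^2dt$, we say that it has \emph{rate} $\varsigma^2$. The exponential inequality and a union bound show that, on an overwhelming event,
\begin{equation}\label{eq:modulus}
|m_t-m_s|\preceq\varsigma\,(|t-s|\vee r^2)^{1/2}\qquad\text{for all }s,t\in[0,1].
\end{equation}

\subsection{Estimates on the separation}

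\begin{prop}\label{prop:pair}
There are $c_1\in(0,\gamma)$ and $C_1\ge1$, depending only on $d,\alpha,z$, such that the following holds for all small $\delta$. Suppose that $\|v_0\|_{C^{\alpha-2\delta}}\le K$, $\nu\le r^2$ and $|R_0|\le r/2$, and put
\[
T=T(r):=r^{\gamma+C_1\delta}.
\]
Then, with probability at least $1-r^{c_1}$, we have $T<T_*$ and
\[
|R_t|<r,\qquad|R_t-R_0-M_t|<r^{1+c_1}\qquad\text{for all }t\le T,
\]
where $M$ is the martingale \eqref{eq:M}.
\end{prop}

\begin{proof}
\emph{Step 1: decomposition.}
Let $a=\alpha-3\delta$. By Lemma \ref{lem:short}, the event $\{\ft^a_{r^{-\delta}}>r^\gamma\}$ is overwhelming. Let $\fs$ be the minimum of $T$, $\ft^a_{r^{-\delta}}$ and the first time at which $|R|=r$. We work on $[0,\fs]$ and stop all martingales at $\fs$. We will apply \eqref{eq:modulus} to $O(\log(1/r))$ martingales, including $B$ and $B'$. We restrict to the overwhelming event on which all these bounds hold and $\ft^a_{r^{-\delta}}>r^\gamma$.

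For $N\le r^{-2}$ we may replace $a$ by $\alpha$ in any estimate written with $\preceq$. The sums over higher frequencies that occur below are geometric, because $a>0$ and $a+z>1$. Note that $1-\alpha=(\gamma+z)/2$, so that $\|\nabla w_N\|_\infty\preceq N^{(\gamma-z)/2}$.

Subtracting \eqref{eq:key} for the two tracers gives
\begin{equation}\label{eq:diff}
\int_s^t[v_N]\,d\tau=-[w_N]\Big|_s^t-\int_s^t(Q_N^X-Q_N^Y)\,d\tau+\sigma\int_s^t[A^{-1}dW_N]+m_N\Big|_s^t ,
\end{equation}
where $dm_N=\sqrt{2\nu}\,(\nabla w_N(X)\,dB-\nabla w_N(Y)\,dB')$. With $b_N=N^{-\xi/2}\min\{1,Nr\}\le r^{\xi/2}$, we have
\begin{equation}\label{eq:sizes}
|[v_N]|\preceq b_NN^{z/2},\qquad|[w_N]|\preceq b_NN^{-z/2},\qquad|Q_N^X|+|Q_N^Y|\preceq N^{1-\xi}.
\end{equation}
The two martingales in \eqref{eq:diff} have rates $\preceq b_N^2$ and $\preceq r^2N^{\gamma-z}$, respectively.

Let $\tilde R_t=\int_0^t[v]\,d\tau$ and $\mathsf a_N=\nabla w_N(Y)$. For $N\le1/r$, Lemma \ref{lem:corrector} gives
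\begin{equation}\label{eq:low}
Q_N^X-Q_N^Y=\big[G_N^{v(X)}\big]-\mathsf a_N\frac{d\tilde R}{dt},\qquad\big|\big[G_N^{v(X)}\big]\big|\preceq rN^\gamma .
\end{equation}

\emph{Step 2: a Young integral.}
Let $N\le1/r$. By the differentiated form of \eqref{eq:key} and by \eqref{eq:G}, the drift of $\mathsf a_N$ is $\preceq N^{(\gamma+z)/2}$, and its martingale part has rate $\preceq N^\gamma$. Use this for $|t-s|\le N^{-z}$, and use the bound $|\mathsf a_N|\preceq N^{(\gamma-z)/2}$ otherwise. We get
\[
|\mathsf a_N(t)-\mathsf a_N(s)|\preceq N^{\gamma/2}(|t-s|\vee r^2)^{1/2}.
\]
Define
\[
\Theta=r^{\xi/2}+\sup_{0\le s<t\le\fs}\frac{|\tilde R_t-\tilde R_s|}{(t-s)^{1/2}} .
\]
This is finite, since $|d\tilde R/dt|\preceq1$.

Bisect $[s,t]$ repeatedly until the pieces have length at most $r^2$. Two successive Riemann sums for $\int_s^t\mathsf a_N\,d\tilde R$ differ by $\preceq N^{\gamma/2}\Theta(t-s)$. The last sum differs from the integral by $\preceq N^{\gamma/2}r(t-s)$. There are $O(\log(1/r))$ bisections, so
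\begin{equation}\label{eq:Young}
\Big|\int_s^t\mathsf a_N\,d\tilde R\Big|\preceq N^{\gamma/2}\big(N^{-z/2}+(t-s)^{1/2}\big)\,\Theta\,(t-s)^{1/2}.
\end{equation}

\emph{Step 3: confinement.}
Let $N\le1/r$. If $t-s\le N^{-z}$, then $|\int_s^t[v_N]|\preceq r^{\xi/2}(t-s)^{1/2}$ by \eqref{eq:sizes}. If $t-s>N^{-z}$, we use \eqref{eq:diff}--\eqref{eq:Young} and the inequality $r^{\xi-1}(t-s)\le r^{\xi/2}(t-s)^{1/2}$, valid for $t-s\le r^\gamma$. They give
\[
\Big|\int_s^t[v_N]\,d\tau\Big|\preceq\big(r^{\xi/2}+(r^{-\gamma}T)^{1/2}\Theta\big)(t-s)^{1/2}.
\]
We treat the sum over $N>1/r$ as a single term. We use \eqref{eq:sizes} if $t-s\le r^z$, and the sum of the identities \eqref{eq:diff} otherwise. Its contribution is $\preceq r^{\xi/2}(t-s)^{1/2}$.

Altogether $\Theta\le r^{-C\delta}(r^{\xi/2}+r^{C_1\delta/2}\Theta)$, where $C$ does not depend on $C_1$. For $C_1$ large enough we conclude that
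\begin{equation}\label{eq:Theta}
\Theta\le2r^{\xi/2-C\delta},\qquad|R_\fs-R_0|\le\Theta T^{1/2}+\sqrt{2\nu}\,|B_\fs-B'_\fs|<r/4 .
\end{equation}
This fixes $C_1$. It follows that $\fs=T$ and $|R|<r$ on $[0,T]$, on an overwhelming event.

\emph{Step 4: averaging of the nonlinearity.}
We choose two exponents $0<\theta\ll\vartheta\ll1$, depending only on $d,\alpha,z$, and take $\delta\ll\theta$. In the rest of the proof, exponents denoted by $c>0$ and $C$ do not depend on $\delta$. We claim that, with probability at least $1-r^c$,
\begin{equation}\label{eq:average}
\sup_{t\le T}\Big|\int_0^tQ_N^X\,d\tau\Big|\le r^{1+c}\qquad\text{for all }N\in[r^{\theta-1},r^{-1-\theta}].
\end{equation}
The same statement then holds for $Y$.

Put $|f|_*=\sup_y|f(y)-f(0)|\langle y/r\rangle^{-2}$. For $N$ in this range, \eqref{eq:Q} gives
\begin{equation}\label{eq:Qlip}
|\mathcal Q_N(f)-\mathcal Q_N(f')|\le Cr^{z-1-C\theta}(|f|_*+|f'|_*)\,|f-f'|_* .
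\end{equation}
Also $|v(X+\cdot)|_*\preceq r^\alpha$.

Let $\beta_t=\sqrt{2\nu}B_t$, $\tilde X=X-\beta$ and $u_t=v_t(\tilde X_t+\cdot)$. Then $|\beta_t|\preceq r^{1+\gamma/2}$ and $d\tilde X/dt=u(\beta)$. With $A_\mu=|\nabla|^z-\mu\Delta$, the velocity in this frame solves
\[
du+A_\mu u\,dt=-\Pi\dvg\big((u-u(\beta))^{\otimes2}\big)\,dt+\sigma\,d\tilde W,\qquad
\tilde W_t=\int_0^tdW_s(\tilde X_{s\wedge\fs}+\cdot).
\]
Translations preserve \eqref{eq:cov}. By L\'evy's characterization, $\tilde W$ therefore has the law of $W$. Let $\mathcal B$ be the set of dyadic numbers in $[r^{\vartheta-1},r^{-1-\vartheta}]$, and define the Gaussian field
\[
Z_t=\sigma\sum_{L\in\mathcal B}\int_0^te^{-(t-s)A_\mu}P_L\,d\tilde W_s .
\]

We compare $v(X+\cdot)$ with $Z$ in the seminorm $|\cdot|_*$. Replacing $v(X+\cdot)$ by $u$ costs $\preceq r^{\alpha(1+\gamma/2)}$. The frequencies of $u$ below $\mathcal B$ contribute $\preceq r^{\alpha+\vartheta(1-\alpha)}$, and those above contribute $\preceq r^{\alpha+\vartheta\alpha}$.

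For $L\in\mathcal B$ we use Duhamel's formula. The kernel of $e^{-tA_\mu}P_L\Pi\dvg$ is bounded by $C_me^{-cL^zt}L^{d+1}\langle Ly\rangle^{-m}$, uniformly in $\mu$. So the nonlinear term contributes to $u_L(t,y)$ at most
\[
C\sup_{s\le t}\|v_s\|_{C^a}^2\,L^{1-z}\,(L^{-1}+r+|y|)^{2a}\preceq r^{\alpha+(\alpha+z-1)-C\vartheta}\langle y/r\rangle^2 .
\]
The initial datum contributes less than any power of $r$ once $t\ge t_1:=r^{z(1-2\vartheta)}$. Since $\alpha+z>1$, for small $\vartheta$ we obtain $|v(X+\cdot)-Z|_*\preceq r^{\alpha+c}$ on $[t_1,T]$, with $c$ independent of $\theta$.

Now use \eqref{eq:Qlip} on $[t_1,T]$, and use $|Q_N^X|\preceq r^{\xi-1-\theta}$ on $[0,t_1]$. Since $z>\gamma$, for small $\vartheta$ and $\theta$ we get
\begin{equation}\label{eq:QZ}
\Big|\int_0^tQ_N^X\,d\tau-\int_{t\wedge t_1}^t\mathcal Q_N(Z_\tau)\,d\tau\Big|\le r^{1+c}\qquad(t\le T).
\end{equation}

The matrix $\E(Z_t(y)-Z_t(0))^{\otimes2}$ is even in $y$, and $\mathcal K_N$ is odd. Hence $\E\mathcal Q_N(Z_t)=0$. Moreover,
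\[
|\E Z_t(y)\otimes Z_s(y')|\le Cr^{2\alpha(1-\vartheta)}\exp\big(-cr^{-z(1-\vartheta)}|t-s|\big).
\]
By Wick's formula, for each $t\le r^\gamma$,
\[
\E\Big|\int_{t\wedge t_1}^t\mathcal Q_N(Z_\tau)\,d\tau\Big|^2\le Cr^{2(z-1)+4\alpha+z+\gamma-C\vartheta}=Cr^{2+z-\gamma-C\vartheta}.
\]
Let $c'=(z-\gamma)/8$, and take a grid in $[0,T]$ of mesh $r^{\gamma+c'}$. By Chebyshev's inequality, these integrals are at most $r^{1+c'}$ at all grid points and for all $N$ in the range, with probability at least $1-r^{c'}$. Between grid points, $\int Q_N^X$ changes by $\preceq r^{1+c'-\theta}$. Together with \eqref{eq:QZ}, this proves \eqref{eq:average}.

\emph{Step 5: conclusion.}
Let $N_1=r^{-\gamma}$, which is below $r^{\theta-1}$ for small $\theta$. Write
\[
R_t-R_0=\sum_N\int_0^t[v_N]\,d\tau+\sqrt{2\nu}\,(B_t-B'_t),
\]
and use \eqref{eq:diff} for $N>N_1$. We list the contributions to $R_t-R_0-M_t$ for $t\le T$.
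\begin{itemize}
\item The frequencies $N\le N_1$ give $\preceq rN_1^{1-\alpha}T\le r^{1+\alpha\gamma}$.
\item The terms $[w_N]$ give $\preceq rN_1^{(\gamma-z)/2}$.
\item The martingales $\sum_{N>N_1}m_N$ and $\sqrt{2\nu}(B-B')$ give $\preceq r^{1+\gamma/2}$.
\item For $N_1<N<r^{\theta-1}$, the terms $Q_N^X-Q_N^Y$ give $\preceq r(r^{\theta\gamma/2}+N_1^{(\gamma-z)/2})$, by \eqref{eq:low}, \eqref{eq:Young} and \eqref{eq:Theta}.
\item For $r^{\theta-1}\le N\le r^{-1-\theta}$, they give $\preceq r^{1+c}$ by \eqref{eq:average}.
\item For $N>r^{-1-\theta}$, they give $\preceq r^{1+\theta(\xi-1)}$ by \eqref{eq:sizes}.
\end{itemize}
There remains the martingale $M-\sigma\sum_{N>N_1}\int[A^{-1}dW_N]$. Its modes $|k|\le2N_1$ have total rate at most $Cr^2N_1^\gamma=Cr^{\xi+\gamma(1-\gamma)}$. Its modes $|k|>r^{-1-z/4}$ have total rate at most $Cr^{\xi(1+z/4)}$. In between, the symbols of $A^{-1}$ and $|\nabla|^{-z}$ differ by a relative error of at most $(\mu+\nu)|k|^{2-z}\le Cr^{z/2}$. So this martingale has rate $Cr^{\xi+c}$, and it is $\preceq r^{1+c/2}$ on $[0,T]$.

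Every contribution gains a power of $r$ that does not depend on $\delta$. The proposition follows for $c_1$ small, and then $\delta$ small.
\end{proof}

\subsection{Loss of memory}
Fix a smooth radial probability density $\eta$ supported in the unit ball. Let $J_\ell$ be the convolution with $\eta_\ell=\ell^{-d}\eta(\cdot/\ell)$. Recalling that $n=d/\gamma$, set
\[
C_2=\frac{C_1(n+1)+2}{\gamma},\qquad q=1+C_2\delta .
\]
We assume $C_2\delta\le1$, so that $q^3\le1+7C_2\delta$.

\begin{prop}\label{prop:forget}
Let $\delta$ be small, $\|v_0\|_{C^{\alpha-2\delta}}\le K$, $\nu\le r^2$ and $T=T(r)$. If $|x_1-x_2|\le r^q$ and $\ell,\ell_1,\ell_2\in[r^{q^3},r^q]$, then
\[
\E\,\one_{T<T_*}\big\|J_{\ell_1}S_{0,T}J_\ell\delta_{x_1}-J_{\ell_2}S_{0,T}J_\ell\delta_{x_2}\big\|_1\le Cr^\delta .
\]
\end{prop}

\begin{proof}
Let $f_i=\one_{T<T_*}J_{\ell_i}S_{0,T}J_\ell\delta_{x_i}$, and fix $i,j\in\{1,2\}$. Start $X$ and $Y$ independently from the densities $J_\ell\delta_{x_i}$ and $J_\ell\delta_{x_j}$. Then $|R_0|\le3r^q$. With $R_T$ reduced to $[-\pi,\pi)^d$,
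\[
r^d\,\E\langle f_i,f_j\rangle=\E\,\one_{T<T_*}\,g(R_T/r),\qquad g=\eta_{\ell_i/r}*\eta_{\ell_j/r}.
\]

We apply Proposition \ref{prop:llt} to the martingale $t\mapsto(R_0+M_{r^\gamma t})/r$, with
\[
\tau=r^{C_1\delta},\qquad\varepsilon=r^{c_1/4},\qquad\varrho=3r^{C_2\delta}.
\]
We stop it at $\tau$, or earlier if one of the two inequalities in Proposition \ref{prop:pair} fails or if $T_*$ is reached. Early stopping has probability at most $r^{c_1}$. Since $D$ is locally Lipschitz, \eqref{eq:DT} shows that the error in the quadratic variation is at most $Cr^{c_1}\le\varepsilon^3$. Given $v$, the density of $X_t$ is at most $C\ell^{-d}$ by the maximum principle. Hence, for small $\delta$,
\[
\PP(t<T_*,\ |R_t|\le2\varepsilon r)\le C\varepsilon^dr^{-7dC_2\delta}\le\varepsilon .
\]
Thus all the hypotheses hold. We have $\|g\|_{C^2}\le Cr^{-7(d+2)C_2\delta}$, and $\varrho^\gamma\tau^{-n-1}\le Cr^{2\delta}$ by the choice of $C_2$. Replacing the stopped martingale by $R_T/r$ costs at most $Cr^{c_1}\|g\|_{C^1}$. For small $\delta$ we conclude that
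\[
\big|r^d\,\E\langle f_i,f_j\rangle-c_*\tau^{-n}\big|\le Cr^{2\delta}.
\]
The main term does not depend on $i,j$. Therefore $r^d\,\E\|f_1-f_2\|_2^2\le Cr^{2\delta}$.

For every $x\in\T^d$,
\[
\|f_1-f_2\|_1\le Cr^{d/2}\|f_1-f_2\|_2+\int_{\T^d\setminus B(x,2r)}(f_1+f_2).
\]
Average over $x$ with the density $S_{0,T}J_\ell\delta_{x_1}$. By Proposition \ref{prop:pair}, the last term then has expectation at most $2r^{c_1}$.
\end{proof}

We now fix $\delta$ so that both propositions hold. Assume $v_0\in C^{\alpha-\delta}$ and $\|v_0\|_{C^{\alpha-2\delta}}<K$, and write $\ft=\ft_K^{\alpha-2\delta}$. By the Markov property, Proposition \ref{prop:forget} applies to $S_{t,t+T}$ on the event $\{t<\ft\}$, conditionally on the past up to time $t$. We iterate it along the scales
\[
r_j=r^{q^j},\qquad T_j=T(r_j),\qquad J^{j}=J_{r_j}\qquad(j\ge0).
\]

\begin{lem}\label{lem:reg}
For every $y\in\T^d$, all $\mu,\nu$ as in \eqref{eq:Pr}, and every interval $I\subset[2r^\gamma,1]$ of length $r^\gamma$,
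\[
\frac1{|I|}\int_I\E\,\one_{t<\ft}\|\Gamma_t^y-J_{r^q}\Gamma_t^y\|_1\,dt\le Cr^{\delta/2}+Cr^{-\gamma}\nu^{\delta/2}.
\]
\end{lem}

\begin{proof}
We omit $y$ and put $e_j(t)=\E\,\one_{t<\ft}\|(1-J^{j+1})\Gamma_t\|_1$. With $S=S_{t,t+T_j}$,
\begin{align*}
(1-J^{j+1})\Gamma_{t+T_j}&=(1-J^{j+2})\Gamma_{t+T_j}+(J^{j+2}-J^{j+1})S(1-J^{j+2})\Gamma_t\\
&\quad+\int(J^{j+2}-J^{j+1})SJ^{j+2}\delta_x\;\Gamma_t(x)\,dx .
\end{align*}
If $\nu\le r_j^2$, Proposition \ref{prop:forget} at scale $r_j$ controls the last term. We get
\[
e_j(t+T_j)\le e_{j+1}(t+T_j)+2e_{j+1}(t)+Cr_j^\delta .
\]
Let $I_j=[\inf I-\sum_{i<j}T_i,\ \sup I]$. Since $\sum_iT_i\le r^\gamma$, we have $I_j\subset[r^\gamma,1]$ and $|I_j|\le2|I|$. Let $j_*$ be the first index with $r_j^2<\nu$. Integrating in time and iterating,
\begin{equation}\label{eq:cascade}
\int_Ie_0\,dt\le C|I|\sum_{j<j_*}3^jr_j^\delta+3^{j_*}\int_{r^\gamma}^1e_{j_*}\,dt .
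\end{equation}
The scales decrease super-exponentially, so $3^j\le Cr_j^{-\delta/2}$. The sum in \eqref{eq:cascade} is therefore at most $Cr^{\delta/2}$.

The last term is controlled by molecular diffusion. Nash's argument \cite{Na} is not affected by a divergence-free drift, and gives $\|\Gamma_t\|_\infty\le C(\nu t)^{-d/2}$ for $t\le1$. We also have the entropy inequality
\[
\frac d{dt}\int\Gamma_t\log\Gamma_t=-\nu\int\frac{|\nabla\Gamma_t|^2}{\Gamma_t}\le-\nu\|\nabla\Gamma_t\|_1^2,
\]
and the entropy of a probability density on $\T^d$ is bounded below. Hence, for every realization of $v$,
\[
\int_{r^\gamma}^1\one_{t<\ft}\|\nabla\Gamma_t\|_1\,dt\le C\Big(\frac1\nu\log\frac2{\nu r^\gamma}\Big)^{1/2}\le\frac C{r_{j_*}}\log\frac1{r_{j_*}} .
\]
Now use $\|(1-J_\ell)f\|_1\le\ell\|\nabla f\|_1$ and $q\ge1+2\delta$. The last term in \eqref{eq:cascade} is at most
\[
C\,3^{j_*}r_{j_*}^{2\delta}\log(1/r_{j_*})\le Cr_{j_*}^\delta\le C\nu^{\delta/2}.\qedhere
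\]
\end{proof}

\begin{lem}\label{lem:overlap}
For every small $r$ there is $\nu_0>0$ such that, if $\nu\le\nu_0$ and $|y-y'|\le r^q/2$, then
\[
\E\,\one_{r^\gamma<\ft}\big\|\Gamma^y_{r^\gamma}-\Gamma^{y'}_{r^\gamma}\big\|_1\le Cr^{\delta/2}.
\]
\end{lem}

\begin{proof}
Let $f_t=\Gamma_t^y-\Gamma_t^{y'}$ and $I=[2r_2^\gamma,3r_2^\gamma]$. Since $C_2\gamma>C_1$, every $t\in I$ satisfies $t\le T_1$ and $t+T_0\le r^\gamma$. With $S=S_{t,t+T_0}$, the contraction property in $L^1$ gives, on $\{r^\gamma<\ft\}$,
\begin{align*}
\|f_{r^\gamma}\|_1\le\|f_{t+T_0}\|_1&\le\|(1-J^3)f_{t+T_0}\|_1+\|(1-J^3)f_t\|_1\\
&\quad+\iint\|J^3SJ^3(\delta_x-\delta_{x'})\|_1\,\Gamma_t^y(x)\Gamma_t^{y'}(x')\,dx\,dx' .
\end{align*}
Take expectations on this event and average over $t\in I$.

For the first two terms, apply Lemma \ref{lem:reg} at scale $r_2$ on the intervals $I+T_0$ and $I$. They contribute at most $Cr_2^{\delta/2}+Cr_2^{-\gamma}\nu^{\delta/2}$.

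In the double integral, the pairs at distance at most $r_1$ contribute at most $Cr^\delta$, by Proposition \ref{prop:forget} at scale $r$. The other pairs contribute at most $2\PP(t<T_*,\ |R_t|>r_1)$, for tracers started at $y$ and $y'$. If $\nu\le r_1^2$, this is at most $2r_1^{c_1}$ by Proposition \ref{prop:pair} at scale $r_1$. The claim follows for $\nu_0$ small.
\end{proof}

\subsection{Dissipation}

\begin{prop}\label{prop:gap}
For every $K_0\ge1$ and $t>0$ there is $c>0$ such that, whenever $\|v_0\|_{C^{\alpha-\delta}}\le K_0$, $\rho_0\in L^2$ has zero mean and \eqref{eq:Pr} holds,
\[
2\nu\,\E\int_0^{t\wedge T_*}\|\nabla\rho_s\|_2^2\,ds\ge c\|\rho_0\|_2^2 .
\]
\end{prop}

\begin{proof}
By Lemma \ref{lem:short} we can fix $K$, depending on $K_0$, so that $\PP(s<\ft)\ge3/4$ for all small $s$. Next fix $r$ so small that $s:=r^\gamma\le t$ has this property and the bound in Lemma \ref{lem:overlap} is at most $1/4$. Let $\nu_0$ be given by that lemma.

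If $\nu\ge\nu_0$, Poincar\'e's inequality gives $\|\rho_s\|_2^2\le e^{-2\nu_0s}\|\rho_0\|_2^2$ on $\{s<\ft\}$, and the claim follows from \eqref{eq:balance}.

Let $\nu\le\nu_0$. The kernel $\Gamma_s^y(x)$ is a probability density in each variable. On $\{s<\ft\}$ we therefore have the fluctuation--dissipation relation (cf.\ \cite{DE})
\begin{equation}\label{eq:FDR}
\|\rho_0\|_2^2-\|\rho_s\|_2^2=\frac12\iint\big(\rho_0(y)-\rho_0(y')\big)^2\,\langle\Gamma_s^y,\Gamma_s^{y'}\rangle\,dy\,dy' .
\end{equation}
Suppose $|y-y'|\le r^q/2$. By Lemma \ref{lem:overlap} and Markov's inequality, with probability at least $1/2$ we have both $s<\ft$ and $\|\Gamma_s^y-\Gamma_s^{y'}\|_1\le1$. In that case
\[
\langle\Gamma_s^y,\Gamma_s^{y'}\rangle\ge(2\pi)^{-d}\Big(\int\min\{\Gamma_s^y,\Gamma_s^{y'}\}\Big)^2\ge\frac{(2\pi)^{-d}}4 .
\]
Take expectations in \eqref{eq:FDR} and use Plancherel's theorem:
\[
\E\,\one_{s<\ft}\big(\|\rho_0\|_2^2-\|\rho_s\|_2^2\big)\ge c\sum_{k\ne0}|\hat\rho_0(k)|^2\int_{|x|\le r^q/2}(1-\cos k\cdot x)\,dx .
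\]
The integral is positive for each $k\ne0$, and it tends to the volume of the ball as $|k|\to\infty$. So it is bounded below uniformly in $k$.
\end{proof}

We can now prove the results stated in the introduction.

\begin{proof}[Proof of Theorem \ref{thm:local}]
Part (i) is contained in Proposition \ref{prop:gap}.

For part (ii), take $\delta$ small in terms of $\epsilon$, and $K$ large. First choose $r$ with $T(r)=t$. For $\nu\le r^2$, Proposition \ref{prop:pair} shows that $t<T_*$ and $|R_t|\le t^{1/(\gamma+C_1\delta)}$ with probability at least $1-r^{c_1}$. This gives the upper bound.

For the lower bound choose $r$ with $3r^\gamma=t$, and let $y$ be the starting point. For small $\nu$, Lemma \ref{lem:reg} provides a deterministic time $s\in[2t/3,t]$ such that
\[
\E\,\one_{s<\ft}\|(1-J_{r^q})\Gamma_s^y\|_1\le Cr^{\delta/2}.
\]
Write $\Gamma_t^y=S_{s,t}J_{r^q}\Gamma_s^y+S_{s,t}(1-J_{r^q})\Gamma_s^y$. The first term is at most $Cr^{-qd}$ pointwise, and $S_{s,t}$ does not increase the $L^1$ norm of the second. Given $v$, the tracers are independent with law $\Gamma_t^y$. Hence
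\[
\PP\big(t<\ft,\ |R_t|\le r^{q+\delta}\big)\le Cr^{d\delta}+Cr^{\delta/2}.
\]
For small $t$, Lemma \ref{lem:short} gives $\PP(\ft\le t)\le Ce^{-cK^2}$. Now let $\nu\to0$, then $t\to0$, and finally $K\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:2d}]
Here $T_*=\infty$. By \eqref{eq:energy} there is $C_*$ such that $\E\|v_t\|_2^2\le\frac14\|v_0\|_2^2+C_*$ at $t=2$.

Suppose first that $\|v_0\|_2^2\le4C_*$. By Proposition \ref{prop:global} there is $K_0$ such that $\|v(1)\|_{C^{\alpha-\delta}}\le K_0$ with probability at least $1/2$. Apply Proposition \ref{prop:gap} on $[1,2]$, conditionally on the past up to time $1$. Since $\|\rho_1\|_2\le\|\rho_0\|_2$, there is $c_2\in(0,1)$ with
\begin{equation}\label{eq:contract}
\E\|\rho_2\|_2^2\le(1-c_2)\|\rho_0\|_2^2 .
\end{equation}

To handle large energies we use a weight, as in the proof of Harris' theorem in \cite{HM}. Put
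\[
\mathcal V_t=(1+\lambda\|v(t)\|_2^2)\|\rho_t\|_2^2,\qquad\lambda=\frac{c_2}{4C_*}.
\]
For every $v_0$,
\[
\E\mathcal V_2\le\E\|\rho_2\|_2^2+\lambda\big(\tfrac14\|v_0\|_2^2+C_*\big)\|\rho_0\|_2^2 .
\]
If $\|v_0\|_2^2\le4C_*$, this is at most $(1-c_2/2)\mathcal V_0$ by \eqref{eq:contract}. Otherwise it is at most
\[
\big(1+\tfrac\lambda2\|v_0\|_2^2\big)\|\rho_0\|_2^2\le\frac{1+c_2/2}{1+c_2}\,\mathcal V_0 .
\]
In both cases $\E\mathcal V_2\le(1-c_2/4)\mathcal V_0$. The pair $(v,\rho)$ is a Markov process, so $\E\mathcal V_{2j}\le(1-c_2/4)^j\mathcal V_0$ for every $j$. The theorem follows, because $\|\rho_t\|_2$ is non-increasing.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:stat}]
Let $\mu>0$. Part (i) follows from Proposition \ref{prop:global}, stationarity, and the uniform moment bounds on $\|v\|_2$. The exponential bound in (ii) follows from Theorem \ref{thm:2d} after integrating over $v_0$. By (i), there is $K_0$ such that $\|v_0\|_{C^{\alpha-\delta}}\le K_0$ with probability at least $1/2$. The other bound in (ii) then follows from Proposition \ref{prop:gap}.

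For $\mu=0$, take stationary solutions with viscosities tending to zero. By (i) and the equation, they have uniform moment bounds in $L^\infty_tC^a_x$ and in $C^{1/4}_tH^{-2}_x$ on bounded time intervals. Their laws are therefore tight in $C([0,\infty);C^a)$ for every $a<\alpha$. Uniform convergence allows us to pass to the limit in the nonlinear term. As in \cite{FG}, every limit point is then a stationary, probabilistically weak solution of \eqref{eq:NS} with $\mu=0$. We fix one of them. It satisfies (i) by Fatou's lemma. For fixed $\nu$ and $\rho_0$, the quantity $\|\rho_t\|_2^2$ is a bounded continuous function of $v\in C([0,t]\times\T^2)$, and \eqref{eq:Pr} holds for all small $\mu$. Hence (ii) passes to the limit for every $\nu\in(0,1]$.

For (iii), extend $v$ to a stationary process on $\R$ and $b$ to a two-sided Brownian motion. Set $\rho_t=\int_{-\infty}^tS_{s,t}g\,db_s$, which is a Wiener integral given $v$. By (ii) the integral converges, and it defines a stationary solution with
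\[
\E\|\rho\|_2^2=\int_0^\infty\E\|S_{0,t}g\|_2^2\,dt\le C\|g\|_2^2 .
\]
Finally, \eqref{eq:balance} and (ii) give
\[
2\nu\,\E\|\nabla\rho\|_2^2=2\nu\int_0^\infty\E\|\nabla S_{0,t}g\|_2^2\,dt=\|g\|_2^2 .\qedhere
\]
\end{proof}

\end{document}
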